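\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\OO}{\hat{\mathcal O}}
\newcommand{\TT}{\mathcal T}
\newcommand{\jb}{\bar\jmath}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Fluctuation theorem and subexponential current deviations\\ for chains of coupled rotors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the heat current in a Hamiltonian chain of $N\ge3$ rotors with a Langevin heat bath at each end. For every length and all temperatures, we prove that the time-averaged current satisfies a large deviation principle on the whole real line, and that the rate function has the Gallavotti--Cohen symmetry. Out of equilibrium this rate function is degenerate: it vanishes on the entire interval between zero and the mean current. The reason is that a rapidly spinning rotor stops the flow of heat and takes very long to slow down. By averaging the oscillating forces to all orders, we find the true size of these deviations. Their probability decays like $\exp(-t^{\alpha})$, up to constants in the exponent, with $\alpha=1/(2\lceil N/2\rceil-2)$.
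\end{abstract}

\section{Introduction}

The fluctuation theorem of Gallavotti and Cohen \cite{GC} compares the probabilities of opposite values of the entropy production over a long time. For stochastic dynamics \cite{Ku,LS}, and in particular for oscillators between two heat baths \cite{EPR,MNV}, the underlying finite-time identity is a short computation. The hard part is the large deviation principle (LDP) which turns it into a statement about rates. Rey-Bellet and Thomas \cite{RT} obtained one for anharmonic chains whose interaction is at least as stiff as the pinning. They showed that the cumulant generating function is analytic on an interval, which gives an LDP for a range of values. Harmonic networks are treated in \cite{JPS}. In both cases the system relaxes exponentially fast.

This last property is lost when the chain can store energy in breathers \cite{HM}, and rotors are the basic example. Cuneo, Eckmann and Poquet \cite{CEP} averaged the forces acting on a fast rotor and proved that a chain of three rotors relaxes at a stretched exponential rate. The result was extended to four rotors in \cite{CE}, and the rate was shown to be optimal in \cite{CP}. Longer chains were studied without noise in \cite{CEW,DLS}, while the existence of their steady state is listed as open in \cite{IOS}. To our knowledge, no LDP for the current, and hence no asymptotic fluctuation theorem, has been proved for a chain of three or more rotors. We settle this question for all lengths.

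Let $N\geq3$. The rotors have angles $q_i\in\mathbb T=\R/2\pi\mathbb Z$ and momenta $p_i$. Only the differences $r_i=q_{i+1}-q_i$ matter, so we take $x=(r,p)$ in $\Omega=\mathbb T^{N-1}\times\R^N$. The Hamiltonian is
\[
H=\sum_{i=1}^N\frac{p_i^2}2-\sum_{i=1}^{N-1}\kappa_i\cos r_i~,\qquad \kappa_i>0~.
\]
With $\kappa_0=\kappa_N=0$, the process $X_t$ solves
\begin{equation}\label{e:sde}
\begin{aligned}
\dd r_i&=(p_{i+1}-p_i)\,\dd t~,\\
\dd p_i&=(\kappa_i\sin r_i-\kappa_{i-1}\sin r_{i-1})\,\dd t+\ind_{i\in\{1,N\}}\bigl(-\gamma_ip_i\,\dd t+\sqrt{2\gamma_iT_i}\,\dd B^i_t\bigr)~,
\end{aligned}
\end{equation}
where $\gamma_1,\gamma_N,T_1,T_N>0$ and $B^1,B^N$ are independent Brownian motions. The power delivered to the second rotor by the first, and its time integral, are
\[
j=-\kappa_1p_2\sin r_1~,\qquad Q_t=\int_0^tj(X_s)\,\dd s~.
\]

\medskip\noindent{\bf Notation}. We set
\[
\Delta=\frac1{T_N}-\frac1{T_1}~,\qquad m=\lceil N/2\rceil~,\qquad \alpha=\frac1{2m-2}~.
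\]
The index $b$ runs over the rotors coupled to a bath, and $\partial_b=\partial_{p_b}$. The other rotors are called \emph{interior}. The letters $c,C$ denote positive constants which may change from line to line. A probability measure $\nu$ on $\Omega$ is \emph{admissible} if $\nu(e^{\delta|p|^2})<\infty$ for some $\delta>0$. Every point mass is admissible.

\begin{theorem}\label{t:main}
The process \eqref{e:sde} has a unique invariant probability measure $\pi$. It is admissible, and $\jb=\pi(j)$ has the same sign as $\Delta$. Let $\mathcal S$ be the closed interval with endpoints $0$ and $\jb$. There is a convex function $I:\R\to[0,\infty]$ with compact level sets such that the following holds for every admissible initial law $\nu$.
\begin{itemize}
\item[(i)] For every Borel set $G\subset\R$,
\[
-\inf_{G^\circ}I\le\liminf_{t\to\infty}\frac1t\log\PP_\nu\Bigl(\frac{Q_t}t\in G\Bigr)\le\limsup_{t\to\infty}\frac1t\log\PP_\nu\Bigl(\frac{Q_t}t\in G\Bigr)\le-\inf_{\overline G}I~.
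\]
\item[(ii)] $I(-a)=I(a)+\Delta\,a$ for all $a\in\R$.
\item[(iii)] $I(a)=0$ if and only if $a\in\mathcal S$.
\item[(iv)] If $a\in\mathcal S$ and $0<\delta<|a-\jb|$, there are $c,C>0$ such that for all large $t$,
\[
e^{-Ct^\alpha}\le\PP_\nu\bigl(|Q_t/t-a|<\delta\bigr)\le e^{-ct^\alpha}~.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The proof and Varadhan's lemma show that $e(\lambda)=\lim t^{-1}\log\EE_\nu e^{\lambda Q_t}$ exists for all $\lambda\in\R$, is finite, and is the Legendre transform of $I$. If $\Delta>0$, then $e$ vanishes on $[-\Delta,0]$, whereas $e(\lambda)=e(-\Delta-\lambda)\ge\lambda\jb$. Thus $e$ has corners at $0$ and $-\Delta$, in contrast with \cite{RT}. In particular, the G\"artner--Ellis theorem cannot give (i).
\end{remark}

\begin{remark}
Rotor chains are believed to obey Fourier's law. For such systems, the additivity principle \cite{BD} predicts a rate function which vanishes only at the mean current. By (iii), this prediction fails for rotors if $t\to\infty$ is taken before $N\to\infty$. The closest result we know is that of Lefevere, Mariani and Zambotti \cite{LMZ}, who found a flat part for tracer particles moving between hot scatterers. There it is caused by slow particles, and the analysis rests on an explicit renewal structure.
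\end{remark}

We use the idea of \cite{CEP}, which is to treat the inverse of a large momentum as a small parameter and to remove oscillating terms by successive corrections. At first order, it shows that the current is almost a total derivative whenever some interior rotor is fast. This replaces the missing spectral gap. At high order, it gives the drift and the diffusion of a fast rotor at any depth in the chain. From these we obtain a Lyapunov function, and also the cost of keeping the middle rotor fast for a long time.

In \S\ref{s:ld} we state four propositions and deduce Theorem~\ref{t:main} from them. In \S\ref{s:eff} we derive the effective dynamics of fast rotors, which leads to a Lyapunov function in \S\ref{s:lyap}. In \S\ref{s:block} we show that fast rotors block the current, and we bound from below the probability of a long blockage. The technical input is collected in \S\ref{s:tech}.

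\section{Large deviations and Lyapunov functions}\label{s:ld}

We write $\{f,g\}=\sum_i(\partial_{q_i}f\,\partial_{p_i}g-\partial_{p_i}f\,\partial_{q_i}g)$ and $X_Hf=\{f,H\}$. The generator is
\[
L=X_H+S~,\qquad S=\sum_b\gamma_b(T_b\partial_b^2-p_b\partial_b)~.
\]
With $\Gamma(F)=\sum_b\gamma_bT_b(\partial_bF)^2$, we have $Le^F=(LF+\Gamma(F))e^F$. We let
\[
P^t_\lambda f(x)=\EE_x\bigl[e^{\lambda Q_t}f(X_t)\bigr]~,\qquad P^t=P_0^t~.
\]
The forces are bounded, which has two consequences. First, the interior momenta are Lipschitz in time with a deterministic constant, so that
\begin{equation}\label{e:Qdet}
|Q_t|\le Ct\bigl(t+|p_2(0)|\bigr)~.
\end{equation}
Second, there are $c_0,C_0>0$ such that $D=1+p_1^2+p_N^2$ satisfies, for all small $\delta>0$,
\begin{equation}\label{e:D}
L(\delta D)+2\Gamma(\delta D)\le\delta(C_0-c_0D)~.
\end{equation}
We denote by $d_*=m-1$ the largest distance from a rotor to the nearest bath rotor, so that $\alpha=1/(2d_*)$.

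\begin{proposition}\label{p:V}
There is a smooth function $V\ge1$ such that, outside a compact set,
\[
c|p|^2\le\log V\le C|p|^2~,\qquad LV\le-c|p|^{2-4d_*}V~.
\]
Its derivatives of order at most three are bounded by $C(1+|p|)^CV$.
\end{proposition}

\begin{proposition}\label{p:block}
For each $\eps>0$ there are a compact set $K$ and a smooth function $\Phi$, with $\Phi$ and $\partial_1\Phi$ bounded and $\partial_N\Phi=0$, such that
\[
|j-L\Phi|+(\partial_1\Phi)^2\le\eps D\qquad\text{outside }K~.
\]
\end{proposition}

\begin{proposition}\label{p:long}
For each $R>0$ there are a non-empty bounded open set $O$ and a constant $C$ such that for all $x\in O$ and $t\ge1$,
\[
\PP_x\bigl(p_m(s)\ge R\text{ for all }s\le t\bigr)\ge e^{-Ct^\alpha}~.
\]
\end{proposition}

For the last statement, let $H_1=p_1^2/2-\kappa_1\cos r_1$, which satisfies $X_HH_1=-j$. We introduce
\[
\Psi=\frac{H_1}{T_1}+\frac{H-H_1}{T_N}~,\qquad\omega(\dd x)=e^{-\Psi}\dd x~,\qquad \hat x=(r,-p)~,\qquad\hat f(x)=f(\hat x)~.
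\]

\begin{proposition}\label{p:tech}
\begin{itemize}
\item[(i)] $P^t$ has a density $\varrho_t(x,y)$ which is smooth in $(t,x,y)$ for $t>0$. For each compact set $K$, we have $\varrho_t>0$ on $K\times K$ for all large $t$.
\item[(ii)] For all $\lambda\in\R$ and measurable $f,g\ge0$, we have $\int g\,P^t_\lambda f\,\dd\omega=\int\hat f\,P^t_{-\Delta-\lambda}\hat g\,\dd\omega$.
\item[(iii)] If $\Delta\ne0$ and $\pi$ is an admissible invariant measure, then $\Delta\,\pi(j)>0$.
\end{itemize}
\end{proposition}

The rest of this section contains the proof of Theorem~\ref{t:main}.

\subsection{The mean current}

We use two known results.

\begin{theorem}[Douc--Fort--Guillin \cite{DFG}]\label{t:dfg}
Suppose that some skeleton is irreducible and that compact sets are petite. Let $V\ge1$ be smooth with compact level sets, and assume that $LV\le C\ind_K-\varphi(V)$, where $K$ is compact and $\varphi$ is positive, increasing, concave and differentiable. Then there is a unique invariant probability measure $\pi$, it satisfies $\pi(\varphi\circ V)<\infty$, and
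\[
\|P^t(x,\cdot)-\pi\|_{\rm TV}\le \frac{CV(x)}{\varphi(H_\varphi^{-1}(t))}~,\qquad H_\varphi(u)=\int_1^u\frac{\dd s}{\varphi(s)}~.
\]
\end{theorem}

\begin{theorem}[Merlev\`ede--Peligrad--Rio, a special case of {\cite[Theorem 1]{MPR}}]\label{t:mpr}
Let $(Y_n)$ be a bounded, centred, stationary sequence whose strong mixing coefficients are at most $Ce^{-cn^\alpha}$, with $0<\alpha<1$. For each $\eps>0$ there are $c',C'>0$ such that $\PP(|Y_1+\dots+Y_n|>\eps n)\le C'e^{-c'n^\alpha}$.
\end{theorem}

By Proposition~\ref{p:tech}(i), the time-1 skeleton is irreducible and compact sets are petite. For $0<\theta\le1$ we have $LV^\theta\le\theta V^{\theta-1}LV$. Hence Theorem~\ref{t:dfg} applies to each $V^\theta$, with $\varphi(s)=cs(C+\log s)^{1-2d_*}$. Here $H_\varphi(u)$ grows like $(\log u)^{1/\alpha}$. We find that $\pi$ exists, is unique and is admissible, and that
\begin{equation}\label{e:mix}
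\int\|P^t(x,\cdot)-\pi\|_{\rm TV}\,\nu(\dd x)\le Ce^{-ct^\alpha}
\end{equation}
for each admissible $\nu$. The constants are uniform over point masses in a compact set. If $\Delta\ne0$, the sign of $\jb$ is given by Proposition~\ref{p:tech}(iii). If $\Delta=0$, then $\pi$ is the Gibbs measure and $\jb=0$ by parity.

We next show that the current is essentially carried by a compact set.

\begin{lemma}\label{l:trunc}
For each $\eps>0$ there is a continuous, compactly supported function $h$ with $|\pi(h)-\jb|\le\eps$ such that for every admissible $\nu$,
\[
\PP_\nu\Bigl(\Bigl|Q_t-\int_0^th(X_s)\,\dd s\Bigr|>\eps t\Bigr)\le Ce^{-ct}~.
\]
The constants are uniform over point masses in a compact set.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{p:block} with $\eps'=\eps c_0/(4C_0)$. Let $h=\chi\cdot(j-L\Phi)$, where $0\le\chi\le1$ is continuous, compactly supported and equal to $1$ on $K$. Then $|j-L\Phi-h|\le\eps'D$ everywhere. By It\=o's formula,
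\[
\Bigl|Q_t-\int_0^th\,\dd s\Bigr|\le2\|\Phi\|_\infty+|M_t|+\eps'\int_0^tD\,\dd s~,
\]
where $M$ is a stochastic integral with bounded integrand. Thus $|M_t|>\eps t/4$ has exponentially small probability. By \eqref{e:D}, the process $\exp(\delta D(X_t)+\delta\int_0^t(c_0D-C_0)\dd s)$ is a supermartingale. Hence $\int_0^tD\,\dd s>2C_0t/c_0$ has probability at most $\nu(e^{\delta D})e^{-\delta C_0t}$. This proves the estimate. Taking $\nu=\pi$ and using the ergodic theorem, we get $|\pi(h)-\jb|\le\eps$.
\end{proof}

Under $\PP_\pi$, the variables $Y_n=\int_{n-1}^nh(X_s)\dd s-\pi(h)$ satisfy the assumptions of Theorem~\ref{t:mpr}, by \eqref{e:mix}. For another admissible $\nu$, we discard a small fraction of $[0,t]$ at the beginning and use \eqref{e:mix} to replace the law at that time by $\pi$. Together with Lemma~\ref{l:trunc}, this gives for every $\eps>0$
\begin{equation}\label{e:lln}
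\PP_\nu\bigl(|Q_t/t-\jb|>\eps\bigr)\le Ce^{-ct^\alpha}~.
\end{equation}

In the other direction, we claim that for each compact set $K$, each $\eps>0$ and all large $t$,
\begin{equation}\label{e:zero}
\inf_{x\in K}\PP_x\bigl(|Q_t|\le2\eps t\bigr)\ge e^{-Ct^\alpha}~.
\end{equation}
Indeed, take $h$ from Lemma~\ref{l:trunc}, and take $R$ so large that $h=0$ on $\{p_m\ge R\}$. For $x\in O$, Proposition~\ref{p:long} then gives $\PP_x(|Q_t|\le\eps t)\ge e^{-Ct^\alpha}-Ce^{-ct}$. By Proposition~\ref{p:tech}(i), the process goes from $K$ to $O$ in a fixed time with probability bounded below. By \eqref{e:Qdet}, this changes $Q_t$ by a bounded amount. Since $\alpha<1$, the claim follows.

\subsection{The rate function}

We first consider trajectories which begin and end in $K_0=\{|p|\le1\}$, following the subadditive method of Ruelle and Lanford \cite{La}. Let
\[
\mu_t(\cdot)=\int_{K_0}\PP_x(Q_t/t\in\cdot\,,\ X_t\in K_0)\,\dd x~,\qquad
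I_0(a)=-\lim_{\delta\downarrow0}\limsup_{t\to\infty}\frac1t\log\mu_t\bigl((a-\delta,a+\delta)\bigr)~,
\]
and let $e_0(\lambda)=\sup_a(\lambda a-I_0(a))$. The function $I_0$ is non-negative and lower semicontinuous. Excursions to high energy are controlled by the following lemma.

\begin{lemma}\label{l:fk}
Let $\lambda\in\R$ and $\eps>0$. For all small $\delta>0$, there are a compact set $K$ and a smooth function $u$, with $ce^{\delta D}\le u\le Ce^{\delta D}$, such that
\[
(L+\lambda j)u\le\eps u+C\ind_K~.
\]
In particular, $P^t_\lambda u\le e^{Ct}u$.
\end{lemma}

\begin{proof}
Take $\Phi$ from Proposition~\ref{p:block} with parameter $\eps'$, and let $u=e^{\delta D-\lambda\Phi}$. By \eqref{e:D}, we have outside $K$
\[
\frac{(L+\lambda j)u}u\le\delta(C_0-c_0D)+\lambda(j-L\Phi)+2\lambda^2\Gamma(\Phi)
\le\delta C_0-\bigl(\delta c_0-(|\lambda|+2\lambda^2\gamma_1T_1)\eps'\bigr)D~.
\]
It suffices to take $\delta\le\eps/C_0$ and then $\eps'$ small.
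\end{proof}

\begin{lemma}\label{l:bridge}
The function $I_0$ is convex, and $e_0$ is finite and satisfies $e_0(\lambda)=e_0(-\Delta-\lambda)$. For every compact $K\supset K_0$, all $a,\lambda\in\R$ and all $\delta>0$,
\begin{align}
\liminf_{t\to\infty}\frac1t\log\inf_{x\in K}\PP_x\bigl(|Q_t/t-a|<\delta,\ X_t\in K_0\bigr)&\ge-I_0(a)~,\label{e:low}\\
\lim_{t\to\infty}\frac1t\log\int_KP^t_\lambda\ind_K\,\dd x&=e_0(\lambda)~.\label{e:e0}
\end{align}
\end{lemma}

\begin{proof}
Fix $s$ such that $\varrho_t>0$ on $K\times K$ for all $t\ge s$, and let $c_1=\min_{K\times K}\varrho_s$. Suppose that $I_0(a)<\infty$, and let $0<\eps<\delta/3$. There are arbitrarily large $t_0$ with
\[
\mu_{t_0}((a-\eps,a+\eps))\ge e^{-t_0(I_0(a)+\eps)}~.
\]
Let $t_1=s+t_0$. If $t_0$ is large, the Markov property at time $s$ and \eqref{e:Qdet} give, for all $x\in K$,
\[
\PP_x\bigl(|Q_{t_1}/t_1-a|<2\eps,\ X_{t_1}\in K_0\bigr)\ge c_1e^{-t_0(I_0(a)+\eps)}\ge e^{-t_1(I_0(a)+2\eps)}~.
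\]
We cut $[0,t]$ into intervals of length $t_1$ and a last interval with length in $[s,s+t_1]$. On the last interval, the process returns from $K_0$ to $K_0$ with probability bounded below, and $Q$ changes by a bounded amount. Letting $\eps\to0$, we obtain \eqref{e:low}. Applying \eqref{e:low} on $[0,\theta t]$ and on $[\theta t,t]$, with two values of $a$, shows that $I_0$ is convex.

By \eqref{e:low} and the definition of $I_0$, the measures $\mu_t$ satisfy a weak LDP with rate function $I_0$. By Lemma~\ref{l:fk}, $\int e^{t\lambda a}\mu_t(\dd a)$ grows at most exponentially for each $\lambda$. Hence the $\mu_t$ are exponentially tight, and Varadhan's lemma \cite[Theorem 4.3.1]{DZ} gives \eqref{e:e0} for $K=K_0$, with $e_0<\infty$. The total mass of $\mu_t$ has a positive limit by \eqref{e:mix}, so $I_0\not\equiv\infty$ and $e_0>-\infty$. For general $K$, we add an interval of length $s$ at each end and find
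\[
\int_{K_0}P^t_\lambda\ind_{K_0}\,\dd x\le\int_KP^t_\lambda\ind_K\,\dd x\le C\int_{K_0}P^{t+2s}_\lambda\ind_{K_0}\,\dd x~.
\]
The symmetry of $e_0$ follows from Proposition~\ref{p:tech}(ii) with $f=g=\ind_{K_0}$.
\end{proof}

We now define
\[
e=\max(e_0,0)~,\qquad I(a)=\sup_\lambda\bigl(\lambda a-e(\lambda)\bigr)~.
\]
Since $e$ is finite and $e\ge e(0)=0$, the function $I$ is convex, has compact level sets, and satisfies $I\ge I(0)=0$. The symmetry $e(\lambda)=e(-\Delta-\lambda)$ gives Theorem~\ref{t:main}(ii).

\begin{proof}[Proof of Theorem~\ref{t:main}(i)]
\emph{Lower bound.} Let $\theta\in[0,1]$ and $a'\in\R$. We use \eqref{e:low} on $[0,\theta t]$ and \eqref{e:zero} on $[\theta t,t]$. It follows that $Q_t/t$ lies in any given neighbourhood of $\theta a'$ with probability at least $e^{-t\theta I_0(a')-o(t)}$, where $0\cdot\infty=0$. The lower bound therefore holds with
\[
\tilde I(a)=\inf\{\theta I_0(a'):\ \theta\in[0,1],\ \theta a'=a\}~.
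\]
This is the convex hull of $I_0$ and the point $(0,0)$, and its Legendre transform is $e$. Thus $I$ is the lower semicontinuous envelope of $\tilde I$, and both have the same infimum over any open set.

\emph{Upper bound.} By the Chebyshev bound \cite[Theorem 4.5.3]{DZ} and exponential tightness, it is enough to prove that for every $\lambda$,
\begin{equation}\label{e:up}
\limsup_{t\to\infty}t^{-1}\log\EE_\nu e^{\lambda Q_t}\le e(\lambda)~.
\end{equation}
Fix $\eps>0$. Take $u$ from Lemma~\ref{l:fk}, with $\delta$ so small that $\nu(u)<\infty$ and that \eqref{e:D} holds for $2\delta$. By It\=o's formula,
\[
P^1_\lambda u(x)\le e^\eps u(x)+C\int_0^1\EE_x\bigl[e^{\lambda Q_s}\ind_K(X_s)\bigr]\dd s~.
\]
The last term vanishes if some interior momentum of $x$ is large. Otherwise it is bounded, by \eqref{e:Qdet}. Since $u\to\infty$ as $D\to\infty$, we have $P^1_\lambda u\le e^{2\eps}u$ outside some compact set $K'$.

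For $x\in K'$, the quantities $Q_1$, $\EE_xu(X_1)^2$ and the interior momenta of $X_1$ are bounded. Hence $P^1_\lambda(u\ind_{\Omega\setminus K''})\le u$ on $K'$ for some compact set $K''\supset K'\cup K_0$. We can thus write
\[
P^1_\lambda=M_0+M_1~,\qquad M_1=\ind_{K'}P^1_\lambda\ind_{K''}~,\qquad M_0u\le e^{2\eps}u~,
\]
with non-negative kernels $M_0,M_1$. Moreover, $M_1(x,\dd y)\le C\ind_{K''}(x)\ind_{K''}(y)\dd y$, because $\varrho_1$ is continuous. Singling out the first and the last factor $M_1$, we have
\[
P^n_\lambda=M_0^n+\sum_{k+l=n-1}M_0^kM_1M_0^l+\sum_{k+i+l=n-2}M_0^kM_1P^i_\lambda M_1M_0^l~.
\]
Since $u$ is bounded below, this implies
\[
P^n_\lambda u\le Cu\Bigl((n+1)e^{2\eps n}+\sum_{k+i+l=n-2}e^{2\eps(k+l)}\int_{K''}P^i_\lambda\ind_{K''}\,\dd y\Bigr)~.
\]
We now use \eqref{e:e0}, and the bound $P^s_\lambda u\le Cu$ for $s\le1$. The left-hand side of \eqref{e:up} is then at most $\max(2\eps,e_0(\lambda))$, and $\eps$ was arbitrary.
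\end{proof}

\subsection{The flat part}

\begin{proof}[Proof of Theorem~\ref{t:main}(iii) and (iv)]
The upper bound in (iv) follows from \eqref{e:lln}. For the lower bound, write $a=\theta\jb$ with $0\le\theta<1$. By \eqref{e:lln} and \eqref{e:mix}, there is a compact set $K$ such that for large $t$, the event
\[
\{|Q_{\theta t}-at|<\delta t/2,\ X_{\theta t}\in K\}
\]
has probability at least $1/2$. It remains to apply \eqref{e:zero} on $[\theta t,t]$.

By (i) and \eqref{e:lln} we have $I(\jb)=0$. Since $I(0)=0$, convexity gives $I=0$ on $\mathcal S$. Now let $a>\max(\jb,0)+4\eps$, and take $h$ from Lemma~\ref{l:trunc}. By \eqref{e:mix}, we have $\EE_y\int_0^sh\le s\pi(h)+C$ for all $y\in\supp h$ and $s\ge0$. The strong Markov property at the hitting time of $\supp h$ then gives, for some large $\tau$,
\[
\sup_{x\in\Omega}\EE_x\int_0^\tau h\,\dd s\le \tau\max(\pi(h),0)+C\le\tau\bigl(\max(\jb,0)+2\eps\bigr)~.
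\]
The integrals of $h$ over successive intervals of length $\tau$ are bounded, and their conditional means obey this estimate. By Azuma's inequality and Lemma~\ref{l:trunc}, the event $Q_t/t>\max(\jb,0)+4\eps$ has exponentially small probability. The lower bound in (i) now yields $I(a)>0$. The same argument with $-h$ applies to $a<\min(\jb,0)$.
\end{proof}

\section{Effective dynamics for the fast rotors}\label{s:eff}

We shall need the results of \S\ref{s:eff} and \S\ref{s:lyap} for pieces of the chain as well. In these two sections, the chain is therefore either \eqref{e:sde}, or a chain of $n\ge1$ rotors with a single bath at one end. In both cases $d_*$ is the largest distance to the set of bath rotors.

\subsection{Expected rate}

The following heuristics explain the exponent $\alpha$, and are not used in the proofs. Suppose that a rotor at distance $d$ from a bath has a large momentum $M$. Each bond transmits its oscillations with a factor $M^{-2}$, so that the velocity of the bath rotor oscillates with amplitude $M^{1-2d}$. The dissipated power is of order $M^{2-4d}$, and the rotor stays fast for a time $M^{4d}$. Producing it has probability about $e^{-cM^2}$. With $d=d_*$, a blockage of duration $t$ should thus have probability about $\exp(-ct^{1/(2d_*)})$.

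\subsection{Notations}

Several rotors may be fast at once, and their frequencies may be resonant. We therefore fix a unit vector $v$ in momentum space and work where $p/|p|$ is close to $v$. The rotors with $v_i\ne0$ are called \emph{fast}. We let $d_i$ be the distance from $i$ to the nearest fast rotor, and $d=\min_bd_b\le d_*$. We also write
\[
\ell=v\cdot p~,\qquad\partial_v=v\cdot\partial_q=\{\cdot,\ell\}~,\qquad X_0=p\cdot\partial_q~,\qquad A=\prod_i\cos^2r_i~.
\]

A \emph{monomial} is a function $f(p)e^{ik\cdot q}$, where $k$ is an integer vector with $\sum_i k_i=0$, and $f$ is a homogeneous polynomial divided by a product of linear forms $k'\cdot p$ with $k'\cdot v\ne0$. Its \emph{degree} is the degree of homogeneity of $f$. It is \emph{resonant} if $k\cdot v=0$. We consider formal series with finitely many monomials of each degree, and we denote by $\OO(l)$ such a series whose degrees are at most $l$. The resonant part of a series $f$ is written $\avg f$, and $f$ is \emph{oscillating} if $\avg f=0$.

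The operator $X_0$ multiplies a monomial by $ik\cdot p$. It is thus invertible on oscillating series, and its inverse lowers the degree by one. Finally, $o(1)$ denotes a function which tends to zero, uniformly in $r$, as $|p|\to\infty$ and $p/|p|\to v$.

\begin{proposition}\label{p:eff}
There are a real, finite sum of monomials $W=\ell+\OO(-1)$ and real trigonometric polynomials $\xi_b(r)$ such that
\begin{equation}\label{e:eff}
LW=|p|^{1-4d}\Bigl(-\sum_b\gamma_b\avg{\xi_b^2}+o(1)\Bigr)~,\qquad\partial_bW=|p|^{-2d}\bigl(\xi_b+o(1)\bigr)~.
\end{equation}
Moreover, $\xi_b^2\le2\avg{\xi_b^2}$ and $\sum_b\xi_b^2\ge cA$. If $d=0$, the $\xi_b$ are constants, not all zero.
\end{proposition}

If $d=0$, we simply take $W=\ell$ and $\xi_b=v_b$. We assume from now on that $d\ge1$. For three rotors with only the middle one fast, \eqref{e:eff} is the effective dynamics of \cite{CEP}. A deterministic normal form for one fast rotor in a longer chain appears in \cite{CEW}.

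\subsection{Averaging}

We first average the Hamiltonian. Call a series \emph{local} if its degrees are of the form $2-2l$ with $l\ge0$, and if each monomial of degree $2-2l$ depends on at most $l+1$ consecutive rotors. Clearly $H$ is local.

Suppose that a local series starts with $|p|^2/2$ and is resonant in all degrees above $2-2l$. Let $\chi_l$ be $X_0^{-1}$ applied to its oscillating part of degree $2-2l$. Then $\chi_l$ has degree $1-2l$, and $\{\cdot,\chi_l\}$ lowers degrees by $2l$. Since $\{|p|^2/2,\chi_l\}=-X_0\chi_l$, the map $\exp\{\cdot,\chi_l\}$ removes this oscillating part. It also preserves locality, because the bracket of two monomials vanishes unless they share a rotor.

Starting from $H$ and composing these maps for $l=1,2,\dots$, we obtain an invertible map $\TT$ on formal series. It preserves products and brackets, and $H'=\TT H$ is resonant. Both $\TT-1$ and $\TT^{-1}-1$ lower degrees by at least two.

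Each monomial of $\chi_l$ is oscillating, and thus involves a fast rotor. Consequently, $\chi_l$ does not depend on rotor $i$ if $l<d_i$. For $d_i\ge1$, this gives
\begin{equation}\label{e:zeta}
\TT q_i=q_i+\zeta_i~,\quad\TT p_i=p_i+\sigma_i~,\qquad
\zeta_i=\eta_i+\OO(-2d_i-2)~,\quad\sigma_i=\OO(1-2d_i)~,
\end{equation}
where $\eta_i=\partial_{p_i}\chi_{d_i}$ is oscillating and of degree $-2d_i$. For a fast rotor, $\zeta_i=\OO(-2)$.

\begin{lemma}\label{l:xi}
If $d_b=d$, then $\xi_b=\partial_v\eta_b|_{p=v}$ is a non-zero multiple of the product of $\cos r_i$ over the $d$ bonds between $b$ and the nearest fast rotor.
\end{lemma}

\begin{proof}
By symmetry we may take $b=1$. Then $v_1=\dots=v_d=0\ne v_{d+1}$, and $d_i=d+1-i$ for $i\le d$. Applying $\TT$ to Newton's equations, we get
\[
X_{H'}^2(q_i+\zeta_i)=\kappa_i\sin(r_i+\zeta_{i+1}-\zeta_i)-\kappa_{i-1}\sin(r_{i-1}+\zeta_i-\zeta_{i-1})~.
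\]
The series $X_{H'}q_i$ is resonant, and $X_{H'}$ commutes with $\avg\cdot$. Functions of $r_1,\dots,r_{d-1}$ are resonant, whereas $\sin r_d$ is oscillating. The oscillating terms of highest degree therefore give
\[
X_0^2\eta_d=\kappa_d\sin r_d~,\qquad X_0^2\eta_i=\kappa_i\cos r_i\;\eta_{i+1}\quad(i<d)~.
\]
At $p=v$ we have $X_0=\partial_v$, so that
\[
\eta_1|_{p=v}=(-1)^dv_{d+1}^{-2d}\,\kappa_1\cdots\kappa_d\,\cos r_1\cdots\cos r_{d-1}\,\sin r_d~.
\]
It remains to apply $\partial_v$.
\end{proof}

We set $\xi_b=0$ if $d_b>d$. Taking the resonant part of $\xi_b^2$ replaces exactly one factor $\cos^2r_i$ by $1/2$. This proves the two inequalities on the $\xi_b$ in Proposition~\ref{p:eff}.

\subsection{Proof of Proposition~\ref{p:eff}}

Since $\partial_b=\{q_b,\cdot\}$, we have $\partial_b':=\TT\partial_b\TT^{-1}=\partial_b+\{\zeta_b,\cdot\}$. We compare the operators
\[
L'=\TT L\TT^{-1}=X_{H'}+\sum_b\gamma_b\bigl(T_b\partial_b'^{\,2}-(p_b+\sigma_b)\partial_b'\bigr)
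\qquad\text{and}\qquad L^\circ=X_{H'}+S~.
\]
By \eqref{e:zeta}, their difference lowers degrees by at least $2d$. The operator $L^\circ$ commutes with $\avg\cdot$, and $L^\circ-X_0$ does not raise degrees. A Neumann series thus inverts $L^\circ$ on oscillating series, and the inverse lowers degrees by one.

As $H'$ is resonant and $v_b=0$, we have $X_{H'}\ell=0$ and $\partial_b'\ell=\partial_v\zeta_b$. Hence
\[
f:=L'\ell=\sum_b\gamma_b\Bigl((T_b\partial_b-p_b)\partial_v\zeta_b+T_b\{\zeta_b,\partial_v\zeta_b\}-\sigma_b\,\partial_v\zeta_b\Bigr)=\OO(1-2d)~.
\]
The first term in the sum is oscillating, and the second is $\OO(-4d-1)$. In the third, only the oscillating part of $\sigma_b$ contributes to $\avg f$. Because $p_b+\sigma_b=X_{H'}(q_b+\zeta_b)$, this part equals $X_0\eta_b$ up to terms of lower degree. We conclude that
\[
\avg f=f_0+\OO(-4d)~,\qquad f_0=-\sum_{b:\,d_b=d}\gamma_b\avg{X_0\eta_b\;\partial_v\eta_b}~.
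\]
Here $f_0$ has degree $1-4d$, and equals $-\sum_b\gamma_b\avg{\xi_b^2}$ at $p=v$.

We remove the oscillating part of $f$ with $G=-(L^\circ)^{-1}(f-\avg f)=\OO(-2d)$. Then
\begin{align*}
L'(\ell+G)&=\avg f+(L'-L^\circ)G=f_0+\OO(-4d)~,\\
\partial_b'(\ell+G)&=\partial_v\eta_b+\OO(-2d-1)~.
\end{align*}
Let $W$ be the sum of the terms of $\TT^{-1}(\ell+G)$ of degree at least $-4d$. Since $L$ raises degrees by at most one,
\[
LW=f_0+\OO(-4d)~,\qquad\partial_bW=\partial_v\eta_b+\OO(-2d-1)~.
\]
These are identities between finite sums of monomials, which are smooth functions on a cone around $v$. Homogeneity now gives \eqref{e:eff}.\qed

\section{Lyapunov function}\label{s:lyap}

We now prove Proposition~\ref{p:V}. When $d\ge2$, the leading drift in \eqref{e:eff} vanishes for some values of the angles. We first show that the process cannot remain at such values.

\begin{lemma}\label{l:g}
There are a constant $a_0>0$ and a smooth function $g$, bounded together with all its derivatives, such that $a_0-A\le Lg\le1$.
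\end{lemma}

\begin{proof}
Let $g=\int_0^1(1-t)P^tA\,\dd t$. The noise is additive and all derivatives of the drift are bounded, so all derivatives of $g$ are bounded. Moreover, $Lg=\int_0^1P^tA\,\dd t-A$. We must therefore exclude that $\int_0^1P^tA\,\dd t\to0$ along some sequence of initial conditions.

Given such a sequence, we attach a number $\Lambda_i$ to each bond $(i,i+1)$. It is the initial value of $\max(|p_i|,|p_{i+1}|)$ if the bond contains a bath rotor, and that of $|p_{i+1}-p_i|$ otherwise. Along a subsequence, the angles converge, and each $\Lambda_i$ either stays bounded or tends to infinity. In the second case we call the bond \emph{cut}. We drive all solutions with the same Brownian paths, and pass to further subsequences as needed.

For $t\le1$ we have $p_b(t)=p_b(0)e^{-\gamma_bt}+O(1)$, and $p_i(t)=p_i(0)+O(1)$ for the other rotors. For a cut bond, $\dot r_i/\Lambda_i$ thus converges uniformly on $[0,1]$ to a continuous function with at most one zero. A change of variables then shows that
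\[
\int_0^tF(r_i(s))\,\dd s\longrightarrow\frac t{2\pi}\int_{\mathbb T}F
\]
for every continuous $F$, uniformly in $t\le1$. In particular, the integrated force across the bond tends to zero.

The cut bonds divide the chain into clusters. Consider one with at least two rotors. If it contains a bath rotor, its initial momenta are bounded. If not, they are bounded in a rotating frame. In both cases, Gronwall's inequality shows that its angles $r_i$ converge uniformly to those of the isolated cluster.

In this limit, almost surely, $\cos r_i(t)\ne0$ for almost all $t$. If the cluster has a bath, this holds because its law has a density (see \S\ref{s:smooth}). Otherwise $\cos r_i(t)$ is analytic on $\R$. If it vanished identically, a constant force $\pm\kappa_i$ would act forever on the part of the cluster to the right of the bond, which contradicts conservation of energy.

For every bond, cut or not, we have shown that
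\[
\lim_{\delta\downarrow0}\,\limsup\int_0^1\PP\bigl(|\cos r_i(t)|\le\delta\bigr)\dd t=0~,
\]
where the $\limsup$ is taken along the subsequence. Hence $\int_0^1P^tA\,\dd t$ does not tend to zero.
\end{proof}

We fix $\beta=1/(8\max_bT_b)$.

\begin{lemma}\label{l:cone}
For each unit vector $v$ there are a number $s_v\in(0,1)$ and a function $w_v=v\cdot p/s_v+O(1)$ with the following property. On an open cone containing $\{p\ne0:\ v\cdot p\ge s_v|p|\}$, and for large $|p|$, the function $w_v$ is smooth with polynomially bounded derivatives, and
\[
Le^{\beta w_v^2/2}\le-c|p|^{2-4d_*}e^{\beta w_v^2/2}~.
\]
\end{lemma}

\begin{proof}
For $Y>0$ and $s\in[2^{-1/2},1]$ we have
\[
Le^{\beta Y^2/(2s^2)}=\frac{\beta Y}{s^2}\Bigl[LY+\Bigl(\frac{\beta Y}{s^2}+\frac1Y\Bigr)\Gamma(Y)\Bigr]e^{\beta Y^2/(2s^2)}~.
\]
Note that $\beta T_b/s^2\le1/4$. For $Y=W$, Proposition~\ref{p:eff} bounds the square bracket by
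\[
|p|^{1-4d}\Bigl(-\frac14\sum_b\gamma_b\xi_b^2+o(1)\Bigr)~.
\]
If $d=0$, this is at most $|p|(-c+o(1))$, and we keep $Y=W$. If $d\ge1$, it is at most $|p|^{1-4d}(-c_1A+o(1))$ for some $c_1>0$, and we take $Y=W-c_1\ell^{1-4d}g$. Since $L\ell$ is bounded and $\partial_b\ell=0$,
\begin{equation}\label{e:corr}
L(\ell^{1-4d}g)=|p|^{1-4d}\bigl(Lg+o(1)\bigr)~,\qquad\partial_b(\ell^{1-4d}g)=|p|^{-2d}o(1)~.
\end{equation}
By Lemma~\ref{l:g}, the bracket is then at most $|p|^{1-4d}(-c_1a_0+o(1))$.

In both cases, the bracket is at most $-c|p|^{1-4d}$ for large $|p|$ in a cone around $v$ which does not depend on $s$. We take $s_v$ close enough to $1$, and $w_v=Y/s_v$.
\end{proof}

We glue these functions by adding exponentials, as in \cite{CEP,CE}. The use of finitely many directions, each with its own averaging, is borrowed from Nekhoroshev theory \cite{Lo}.

\begin{proof}[Proof of Proposition~\ref{p:V}]
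The open caps $\{v\cdot p>s_v\}$ cover the unit sphere. Choose a finite subcover, indexed by $v\in\mathcal V$. By compactness there is a $\delta>0$ such that
\[
\max_{v\in\mathcal V}\,v\cdot p/s_v\ge(1+\delta)|p|~.
\]
Let $\psi_v(p)\in[0,1]$ be smooth and homogeneous of degree $0$, equal to $1$ on $\{v\cdot p\ge s_v|p|\}$, and supported in the cone of Lemma~\ref{l:cone}. For large $|p|$ we set
\[
V=\sum_{v\in\mathcal V}\psi_v\,e^{\beta w_v^2/2}~,
\]
and we extend $V$ to a smooth function $V\ge1$ on $\Omega$. The term with the largest $v\cdot p/s_v$ shows that $V\ge\exp(\frac\beta2((1+\delta)|p|-C)^2)$. On the other hand, $0\le w_v\le|p|+C$ wherever a derivative of $\psi_v$ is non-zero. The terms of $LV$ which contain such a derivative are therefore bounded by $Ce^{-c|p|^2}V$. By Lemma~\ref{l:cone}, the other terms add up to at most $-c|p|^{2-4d_*}V$. The bounds on $\log V$ and on the derivatives of $V$ follow from the same observations.
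\end{proof}

\section{Blocking of the current}\label{s:block}

\subsection{Proof of Proposition~\ref{p:block}}

We prove the following by induction on $l=2,\dots,N-1$. For each $\eps>0$ there are a constant $R_l$ and a bounded smooth function $\Phi_l$ of the first $l$ rotors, with $\partial_1\Phi_l$ bounded, such that
\begin{equation}\label{e:ind}
|j-L\Phi_l|+(\partial_1\Phi_l)^2\le\eps(1+p_1^2)\qquad\text{whenever }\max_{2\le i\le l}|p_i|\ge R_l~.
\end{equation}
Let $\psi:\R\to[0,1]$ be smooth, with $\psi=1$ on $(-\infty,1]$ and $\psi=0$ on $[2,\infty)$. Let $\vartheta$ be a smooth function with $\vartheta(s)=1/s$ for $|s|\ge1$. Below, $k$ is a large parameter, and $O_k$ denotes a bound whose constant may depend on $k$.

For $l=2$, observe that $j-L(\kappa_1\cos r_1)=-\kappa_1p_1\sin r_1$. We average this term by setting
\[
\Phi_2=\kappa_1\cos r_1\,\bigl(1+p_1\psi(p_1^2/k)\vartheta(p_2)\bigr)~.
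\]
For $|p_2|\ge1$ we have $\partial_1\Phi_2=O_k(1/|p_2|)$ and
\[
j-L\Phi_2=-\bigl(1-\psi(p_1^2/k)\bigr)\kappa_1p_1\sin r_1+O_k(1/|p_2|)~.
\]
The first term is at most $\kappa_1p_1^2/\sqrt k$ in absolute value. We obtain \eqref{e:ind} by taking first $k$ and then $R_2$ large.

Now let $l\ge3$, and let $\Phi_{l-1}$ satisfy \eqref{e:ind} with $\eps/2$. The energy of the rotors $2,\dots,l-1$,
\[
E=\sum_{i=2}^{l-1}\frac{p_i^2}2+\sum_{i=2}^{l-2}\kappa_i(1-\cos r_i)~,
\]
does not depend on $p_1$ or $p_N$, and satisfies $LE=j+\kappa_{l-1}p_{l-1}\sin r_{l-1}$. If $E$ is large, the induction hypothesis applies. If not, rotor $l$ is fast and we can average the last term. Writing $\psi$ for $\psi(E/k)$, we interpolate between these two cases with
\[
\Phi_l=\int_0^E\psi(s/k)\,\dd s+(1-\psi)\Phi_{l-1}+\kappa_{l-1}\,\psi\,p_{l-1}\vartheta(p_l)\cos r_{l-1}~.
\]
This function is bounded, and $\partial_1\Phi_l=(1-\psi)\partial_1\Phi_{l-1}$. If $E>2k$, then $L\Phi_l=L\Phi_{l-1}$. If $E\le2k$ and $|p_l|\ge1$, then
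\[
j-L\Phi_l=(1-\psi)(j-L\Phi_{l-1})+\frac1k\,\psi'(E/k)\,(LE)\,\Phi_{l-1}+O_k(1/|p_l|)~.
\]
On $\{E\le2k\}$ we have $|LE|\le C\sqrt k$. We can thus choose $k$ so that the middle term is at most $\eps/4$ in absolute value, and so that $E\ge k$ implies $\max_{2\le i<l}|p_i|\ge R_{l-1}$. Next we take $R_l>2\sqrt k$. If $E\le2k$, the condition in \eqref{e:ind} then means that $|p_l|\ge R_l$. For large $R_l$ the last term is at most $\eps/4$, which completes the induction.

We take $\Phi=\Phi_{N-1}$. Where all interior momenta are at most $R_{N-1}$ in absolute value, the construction gives $|j-L\Phi|+(\partial_1\Phi)^2\le C(1+|p_1|)$. This is less than $\eps D$ outside a compact set.\qed

\subsection{Proof of Proposition~\ref{p:long}}

We add to the bath rotors a weak force which makes rotor $m$ accelerate, and we estimate its cost by Girsanov's theorem. Let $W$ be given by Proposition~\ref{p:eff} when $v$ is the $m$th basis vector, so that $\ell=p_m$ and $d=d_*\ge1$. We work in
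\[
\mathcal D=\{p_m>R,\ |p_i|<p_m^{\,\epsilon}\text{ for all }i\ne m\}~,
\]
where $\epsilon\in(0,1)$ is small and $R$ is large. There is no loss in enlarging $R$, and every $o(1)$ tends to zero uniformly on $\mathcal D$ as $R\to\infty$. Let $\tau$ be the exit time from $\mathcal D$. We denote by $\tilde\PP_x$ the law of the process whose generator is
\[
\tilde L=L+\sum_b2\gamma_bT_b\,h_b\partial_b~,\qquad h_b=\Theta\,p_m\,\partial_bW~,
\]
before $\tau$, and $L$ afterwards. The constant $\Theta$ is chosen below. On $\mathcal D$ we have $|h_b|\le C\Theta p_m^{1-2d}$.

\medskip\noindent\emph{The middle rotor accelerates.} Fix $c_1>0$ with $2\sum_b\gamma_bT_b\xi_b^2\ge c_1A$, and let $Y=W+c_1\Theta p_m^{1-4d}g$. By \eqref{e:eff} and \eqref{e:corr},
\[
\tilde LY=p_m^{1-4d}\Bigl(-\sum_b\gamma_b\avg{\xi_b^2}+2\Theta\sum_b\gamma_bT_b\xi_b^2+c_1\Theta Lg+o(1)\Bigr)~.
\]
By Lemma~\ref{l:g}, the second and third terms add up to at least $c_1\Theta a_0$. We fix $\Theta$ so large that, on $\mathcal D$ and for all large $R$,
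\[
p_m^{1-4d}\le\tilde LY\le Cp_m^{1-4d}~,\qquad|\partial_bY|\le Cp_m^{-2d}~,\qquad|Y-p_m|\le1~.
\]
For any fixed $k\ne0$ we have $\tilde LY^k=kY^{k-1}(\tilde LY+(k-1)\Gamma(Y)/Y)$. Hence, for large $R$,
\begin{equation}\label{e:Yk}
c\,Y^{k-4d}\le k^{-1}\tilde LY^k\le C\,Y^{k-4d}\qquad\text{on }\mathcal D~.
\end{equation}

\noindent\emph{The other rotors stay slow.} Without the middle rotor, the rotors $1,\dots,m-1$ form a chain with one bath. Let $L_-$ be its generator, and let $V_-$ be its Lyapunov function from \S\ref{s:lyap}. Then $LV_-=L_-V_-+\kappa_{m-1}\sin r_{m-1}\,\partial_{p_{m-1}}V_-$. We remove the last term by setting
\[
U_-=V_-+\frac{\kappa_{m-1}\cos r_{m-1}}{p_m}\,\partial_{p_{m-1}}V_-~.
\]
Every term of $\tilde LU_--L_-V_-$ carries a factor $O(1/p_m)$. By Proposition~\ref{p:V}, there is an exponent $n_0$, independent of $\epsilon$, such that on $\mathcal D$
\[
\tilde LU_-\le C-c\,p_m^{-n_0\epsilon}V_-+Cp_m^{n_0\epsilon-1}V_-~,\qquad
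|\partial_bU_-|+p_m|U_--V_-|\le Cp_m^{n_0\epsilon}V_-~.
\]
We fix $\epsilon<1/(2n_0)$ and $k=4d+3$. For large $R$ we have $V_-/2\le U_-\le2V_-$. In $\tilde L(U_-Y^{-k})$, the term $U_-\tilde LY^{-k}$ is negative by \eqref{e:Yk}. The cross term is at most $Cp_m^{n_0\epsilon-1}V_-Y^{-k}$, and is absorbed by the negative part of $Y^{-k}\tilde LU_-$. Thus $\tilde L(U_-Y^{-k})\le CY^{-k}$.

We define $U_+$ in the same way for the rotors $m+1,\dots,N$, and we let
\[
Z=Y^{-2}+(U_-+U_+)Y^{-k}~.
\]
For large $R$, we have $\tilde LZ\le-cY^{-4d-2}+CY^{-4d-3}\le0$ on $\mathcal D$. On the boundary of $\mathcal D$ there are two cases. If $p_m=R$, then $Z\ge(R+1)^{-2}$. If $|p_i|=p_m^{\,\epsilon}$ for some $i\ne m$, then $U_-+U_+\ge\frac12\exp(cp_m^{2\epsilon})$, and $Z\ge1$. On the set
\[
O=\{3R<p_m<4R,\ |p_i|<1\text{ for all }i\ne m\}
\]
we have $Z\le R^{-2}/8$. As $Z(X_{t\wedge\tau})$ is a positive supermartingale, $\tilde\PP_x(\tau=\infty)\ge1/2$ for all $x\in O$.

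\medskip\noindent\emph{The cost.} The added drift is bounded. By Girsanov's theorem, the relative entropy of $\tilde\PP_x$ with respect to $\PP_x$ on $[0,t]$ is
\[
\mathcal H_t=\tilde\EE_x\int_0^{t\wedge\tau}\sum_b\gamma_bT_bh_b^2\,\dd s\le C\,\tilde\EE_x\int_0^{t\wedge\tau}Y^{2-4d}\,\dd s~.
\]
We use \eqref{e:Yk} with $k=2$, Jensen's inequality, and \eqref{e:Yk} with $k=4d$. For $x\in O$ and $t\ge1$, this gives
\[
\mathcal H_t\le C\,\tilde\EE_xY^2(X_{t\wedge\tau})\le C\bigl(\tilde\EE_xY^{4d}(X_{t\wedge\tau})\bigr)^{1/(2d)}\le Ct^\alpha~.
\]
The entropy inequality states that $-\tilde\PP_x(\tau>t)\log\PP_x(\tau>t)\le\mathcal H_t+\log2$. Hence $\PP_x(\tau>t)\ge e^{-Ct^\alpha}$.\qed

\section{Smoothness and irreducibility}\label{s:tech}

It remains to prove Proposition~\ref{p:tech}. The arguments are of a standard type, see \cite{EPR,RT,CEP}.

\subsection{Smoothness}\label{s:smooth}

Let $\mathcal M$ be the smallest module of vector fields over the smooth functions which contains $\partial_{p_1}$ and is stable under brackets and under $[\cdot,X_H]$. Suppose that it contains $\partial_{p_1},\dots,\partial_{p_i}$. Then it contains $[\partial_{p_i},X_H]=\partial_{q_i}$. If $i<N$, the field $[\partial_{q_i},X_H]$ equals $\kappa_i\cos r_i\,\partial_{p_{i+1}}$ modulo $\partial_{p_1},\dots,\partial_{p_i}$. One more bracket with $\partial_{q_i}$ gives $\kappa_i\sin r_i\,\partial_{p_{i+1}}$. Hence $\partial_{p_{i+1}}\in\mathcal M$, and by induction $\mathcal M$ contains all vector fields.

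Adding friction to $X_H$ changes these brackets only by fields which have already been obtained. H\"ormander's theorem \cite{Ho} thus gives the smoothness of $\varrho_t$, and of the density of any invariant measure. Only one bath was used, so this applies to chains with a single bath as well.

\subsection{Time reversal}

We have $X_H\Psi=\Delta j$. Along a Hamiltonian trajectory, $\Psi$ therefore increases by $\Delta$ times the integrated current. The Hamiltonian flow preserves volume, and the reversed trajectory carries the opposite current. By a change of variables, the identity of Proposition~\ref{p:tech}(ii) holds for this flow weighted by $e^{\lambda Q_t}$.

The Ornstein--Uhlenbeck semigroup $e^{tS}$ is symmetric with respect to $\omega$ and commutes with $f\mapsto\hat f$. The identity thus also holds for the symmetric splitting scheme which alternates the two evolutions. As the drift is globally Lipschitz, this scheme converges to \eqref{e:sde}. For continuous, compactly supported $f$ and $g$, we can pass to the limit by \eqref{e:Qdet}, which holds for the scheme too. Both sides define Radon measures on $\Omega\times\Omega$, so the general case follows. This proves (ii).

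With $\lambda=0$ and \eqref{e:Qdet}, we obtain in particular
\begin{equation}\label{e:rev}
\varrho_t(x,y)>0\quad\Longleftrightarrow\quad\varrho_t(\hat y,\hat x)>0~.
\end{equation}

\subsection{Irreducibility}

We replace the noises by controls, which can absorb the friction. The remaining drift $X_H$ is recurrent by Poincar\'e's theorem. A control-affine system with unrestricted controls on a connected manifold is controllable if its drift is recurrent and its Lie algebra has full rank everywhere \cite[Chapter 4]{Ju}. Hence any point can be steered to any other.

Let $U$ be a non-empty open set, and let $x_*=(0,0)$ be the unique minimum of $H$. Some control steers $x_*$ into $U$. By continuity, the same control steers into $U$ the whole set $\mathcal N=\{H<H(x_*)+\delta\}$, for some $\delta>0$. With zero control, $H$ does not increase, so that one can wait in $\mathcal N$ for any length of time. Moreover, each point has a neighbourhood which can be steered into $\mathcal N$ in a common time. The support theorem \cite{SV} now shows that for each compact $K$ and all large $t$,
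\begin{equation}\label{e:reach}
P^t(x,U)>0\qquad\text{for all }x\in K~.
\end{equation}

Choose non-empty open sets $U,U'$ with $\varrho_1\ge c$ on $U\times U'$. Then
\[
\varrho_{2t+1}(x,y)\ge c\,P^t(x,U)\int_{U'}\varrho_t(z,y)\,\dd z~.
\]
By \eqref{e:rev} and \eqref{e:reach}, this is positive on $K\times K$ for all large $t$. This proves (i).

\subsection{Sign of the mean current}

Let $f=\dd\pi/\dd\omega$. It is smooth, positive by (i), and solves $(-X_H+S+\Delta j)f=0$. For $k>0$, let $\varphi(s)=\max(-k,\min(k,\log s))$ and $F(s)=\int_0^s\varphi$. Let $\psi_R=\psi(H/R)$, with $\psi$ as in \S\ref{s:block}. We multiply the equation by $\psi_R\varphi(f)$ and integrate by parts. Since $X_H\psi_R=0$, we get
\[
\int\psi_R\,\varphi'(f)\Gamma(f)\,\dd\omega=\Delta\int\psi_R\,j\,\bigl(f\varphi(f)-F(f)\bigr)\dd\omega+\int F(f)\,S\psi_R\,\dd\omega~.
\]
The function $S\psi_R$ is bounded uniformly in $R\ge1$ and vanishes on $\{H<R\}$. As $|F(f)|\le kf$, the last term tends to zero when $R\to\infty$. Moreover, $f\varphi(f)-F(f)$ is non-negative and increases to $f$ as $k\to\infty$. We obtain
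\[
\Delta\,\pi(j)=\int\frac{\Gamma(f)}f\,\dd\omega\ge0~.
\]

Suppose that this vanishes. Then $\partial_1f=\partial_Nf=0$, so that $Sf=0$ and $X_H(fe^{-\Psi})=0$. The function
\[
fe^{-\Psi+H/T_1}=fe^{-\Delta(H-H_1)}
\]
is then annihilated by both $\partial_{p_1}$ and $X_H$. By \S\ref{s:smooth}, it is constant. Since $\partial_Nf=0$, this forces $\Delta=0$. This proves (iii), and completes the proofs of Proposition~\ref{p:tech} and Theorem~\ref{t:main}.

\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{BD} T.~Bodineau and B.~Derrida. Current fluctuations in nonequilibrium diffusive systems: an additivity principle. \emph{Phys. Rev. Lett.} 92 (2004), 180601.

\bibitem{CE} N.~Cuneo and J.-P.~Eckmann. Non-equilibrium steady states for chains of four rotors. \emph{Comm. Math. Phys.} 345 (2016), 185--221.

\bibitem{CEP} N.~Cuneo, J.-P.~Eckmann and C.~Poquet. Non-equilibrium steady state and subgeometric ergodicity for a chain of three coupled rotors. \emph{Nonlinearity} 28 (2015), 2397--2421.

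\bibitem{CEW} N.~Cuneo, J.-P.~Eckmann and C.~E.~Wayne. Energy dissipation in Hamiltonian chains of rotators. \emph{Nonlinearity} 30 (2017), R81.

\bibitem{CP} N.~Cuneo and C.~Poquet. On the relaxation rate of short chains of rotors interacting with Langevin thermostats. \emph{Electron. Commun. Probab.} 22 (2017).

\bibitem{DZ} A.~Dembo and O.~Zeitouni. \emph{Large Deviations Techniques and Applications}, 2nd edition. Springer, 1998.

\bibitem{DFG} R.~Douc, G.~Fort and A.~Guillin. Subgeometric rates of convergence of $f$-ergodic strong Markov processes. \emph{Stochastic Process. Appl.} 119 (2009), 897--923.

\bibitem{DLS} A.~Dymov, L.~Lokutsievskiy and A.~Sarychev. Strict Lyapunov functions and energy decay in Hamiltonian chains with degenerate damping. arXiv:2406.19499.

\bibitem{EPR} J.-P.~Eckmann, C.-A.~Pillet and L.~Rey-Bellet. Entropy production in nonlinear, thermally driven Hamiltonian systems. \emph{J. Stat. Phys.} 95 (1999), 305--331.

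\bibitem{GC} G.~Gallavotti and E.~G.~D.~Cohen. Dynamical ensembles in nonequilibrium statistical mechanics. \emph{Phys. Rev. Lett.} 74 (1995), 2694--2697.

\bibitem{HM} M.~Hairer and J.~C.~Mattingly. Slow energy dissipation in anharmonic oscillator chains. \emph{Comm. Pure Appl. Math.} 62 (2009), 999--1032.

\bibitem{Ho} L.~H\"ormander. Hypoelliptic second order differential equations. \emph{Acta Math.} 119 (1967), 147--171.

\bibitem{IOS} A.~Iacobucci, S.~Olla and G.~Stoltz. Thermo-mechanical transport in rotor chains. arXiv:2006.10431.

\bibitem{JPS} V.~Jak\v si\'c, C.-A.~Pillet and A.~Shirikyan. Entropic fluctuations in thermally driven harmonic networks. \emph{J. Stat. Phys.} 166 (2017), 926--1015.

\bibitem{Ju} V.~Jurdjevic. \emph{Geometric Control Theory}. Cambridge University Press, 1997.

\bibitem{Ku} J.~Kurchan. Fluctuation theorem for stochastic dynamics. \emph{J. Phys. A} 31 (1998), 3719--3729.

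\bibitem{La} O.~E.~Lanford. Entropy and equilibrium states in classical statistical mechanics. In \emph{Lecture Notes in Physics} 20, Springer, 1973, 1--113.

\bibitem{LS} J.~L.~Lebowitz and H.~Spohn. A Gallavotti--Cohen-type symmetry in the large deviation functional for stochastic dynamics. \emph{J. Stat. Phys.} 95 (1999), 333--365.

\bibitem{LMZ} R.~Lefevere, M.~Mariani and L.~Zambotti. Large deviations of the current in stochastic collisional dynamics. \emph{J. Math. Phys.} 52 (2011), 033302.

\bibitem{Lo} P.~Lochak. Canonical perturbation theory via simultaneous approximation. \emph{Russian Math. Surveys} 47 (1992), no.~6, 57--133.

\bibitem{MNV} C.~Maes, K.~Neto\v cn\'y and M.~Verschuere. Heat conduction networks. \emph{J. Stat. Phys.} 111 (2003), 1219--1244.

\bibitem{MPR} F.~Merlev\`ede, M.~Peligrad and E.~Rio. A Bernstein type inequality and moderate deviations for weakly dependent sequences. \emph{Probab. Theory Related Fields} 151 (2011), 435--474.

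\bibitem{RT} L.~Rey-Bellet and L.~E.~Thomas. Fluctuations of the entropy production in anharmonic chains. \emph{Ann. Henri Poincar\'e} 3 (2002), 483--502.

\bibitem{SV} D.~W.~Stroock and S.~R.~S.~Varadhan. On the support of diffusion processes with applications to the strong maximum principle. In \emph{Proc. Sixth Berkeley Symp. Math. Statist. Probab.}, Vol.~III, 1972, 333--359.

\end{thebibliography}

\end{document}
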